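# Two-Sided Bounds for Influence in Undirected Networks and a Criterion for Bond Percolation on Every Graph

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the influence of a set of vertices in the Independent Cascade model on an arbitrary undirected network, up to a universal constant factor in the hazard rates and a factor 2 in the value. The answer is a deterministic optimization problem over vertex weights, whose constraints involve only cuts. Its simplest constraints are the linear inequalities behind the spectral radius of the hazard matrix. The remaining ones bound the Littlestone dimension of the light cuts. The same method gives a max–min cut formula for the probability that two sets are connected, whether this probability is close to 0 or close to 1. For bond percolation, we obtain the threshold for a giant component in any finite network, and the value of $-\ln(1-p_c)$ for any infinite locally finite graph, both up to a universal constant. In particular, we give a geometric condition that is necessary and sufficient for $p_c<1$.

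## 1 Introduction

A contagion starts from a few vertices of a network and crosses each edge independently with a given probability. The expected number of vertices that it reaches is the *influence* of the initial set. This quantity is the objective of influence maximization [14] and the expected final size of a simple epidemic. On an undirected network it is also a mean cluster size in bond percolation. Simulation estimates it for a given network, but does not tell us which features of the network make it large.

On the side of upper bounds, Lemonnier, Scaman and Vayatis [16], following Draief, Ganesh and Massoulié [6], controlled influence by the spectral radius of a *hazard matrix*. Their bounds are attained on some networks, but a large spectral radius does not force a large outbreak. The spectral radius does locate the giant component in dense graphs [4]. For general graphs, Christoph, Morawski and Wigderson [5] proved that above the spectral threshold there is a component whose order is at least a constant times the largest adjacency eigenvalue. This can be a negligible part of the graph.

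On the side of lower bounds, Lyons [19] solved the case of trees, where $1/p_c$ is the branching number. For general graphs, the questions of Benjamini and Schramm [2] led to a series of sufficient conditions for $p_c<1$: heat kernel decay [7], uniform transience [8], and most recently the weighted isoperimetric condition of Hartarsky, Severo and Teixeira [12], which builds on the 2026 solution of the unweighted case. All these conditions yield *uniform* percolation, in which every vertex joins an infinite cluster with probability bounded below. Easo, Severo and Tassion [8] characterized this stronger property for unweighted graphs by counting minimal cutsets. However, a contagion can travel through vertices that are each unlikely to be infected. A spherically symmetric tree of exponential growth with arbitrarily long unbranched stretches has $p_c<1$, yet none of its subgraphs percolates uniformly at any $p<1$.

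In this paper, we give upper and lower bounds that match on every undirected network, up to a universal rescaling of the hazards. We make no assumption on degrees, symmetry, expansion or the size of the transmission probabilities. To our knowledge, this is the first geometric characterization of influence, of the giant component threshold, or of the property $p_c<1$ that applies to all graphs.

Section 2 describes the model and introduces admissible profiles. Section 3 states the bounds. Section 4 applies them to epidemics and percolation, and Section 5 evaluates them on particular networks. The proofs are in the Appendix.

## 2 Information Cascades Model

### 2.1 Influence and effective hazard

A *network* is a set $V$ of $n$ vertices with a symmetric *hazard matrix* $H$, whose entries are finite and nonnegative and whose diagonal is zero. Under $\mathbb P_H$, the edges $\{x,y\}$ are open independently with probabilities $1-e^{-H_{xy}}$. We write $A\leftrightarrow B$ if an open path, possibly of length zero, joins $A$ to $B$.

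The vertices connected to $A$ have the law of the final infected set of the Independent Cascade started from $A$ [14, 16]. The influence of $A$ is therefore
$$\sigma_H(A)=\sum_{x\in V}\mathbb P_H(x\leftrightarrow A).$$
The *effective hazard* between disjoint sets $A$ and $B$ is
$$h_H(A,B)=-\ln \mathbb P_H(A\nleftrightarrow B).$$

### 2.2 Admissible profiles

A *profile* for $A$ is a function $m:V\to[0,1]$ equal to $1$ on $A$. It is a candidate for the vector of infection probabilities. It gives each set $S\subset V$ the *capacity*
$$c(S)=\sum_{x\in S,\ y\notin S}H_{xy}\,m_xm_y .$$

**Definition.** A *tree of cuts* of depth $N\ge1$ is a complete binary tree of depth $N$, with a vertex of $V$ written at each internal node and a subset of $V$ written at each leaf. If $x$ is written at a node, then all the sets in its left subtree must contain $x$, and no set in its right subtree may contain $x$.

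Thus a tree of cuts consists of $2^N$ sets that can be told apart by $N$ adaptive questions of the form "is $x\in S$?". The vertices along a branch are necessarily distinct.

**Definition.** A profile $m$ for $A$ is *admissible* in $H$ if every tree of cuts whose sets are disjoint from $A$ satisfies
$$\max_{S}\,c(S)\ \ge\ N\,\min_x m_x^2 .\tag{1}$$
Here $N$ is the depth, and $S$ and $x$ range over the sets and the vertices written in the tree.

Equivalently, for all $\mu,w>0$, the sets $S\subset V\setminus A$ with $c(S)\le w$ have Littlestone dimension [17] at most $w/\mu^2$ on $\{m\ge\mu\}$. The admissible profiles form a compact set containing $\mathbf 1_A$, and this set grows with $H$.

**Remark.** The tree of depth one with leaves $\{x\}$ and $\emptyset$ gives
$$m_x\le (Hm)_x\qquad(x\notin A).\tag{2}$$
If the spectral radius $\rho(H)$ is below $1$, this implies $m\le (I-H)^{-1}\mathbf 1_A$, and hence $\sum_x m_x\le\sqrt{n|A|}/(1-\rho(H))$. The subcritical $O(\sqrt n)$ behavior found in [6, 16] thus comes from the first of the constraints (1).

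## 3 Two-sided bounds for the influence of a set of vertices

Throughout, $C$ is a single universal constant. The first result says that the infection probabilities are essentially the largest admissible profile.

**Proposition 1.** *For every network and every nonempty $A\subset V$:*

1. *every profile $m$ for $A$ that is admissible in $H$ satisfies $\mathbb P_{CH}(x\leftrightarrow A)\ge 1-e^{-m_x}$ for all $x$;*
2. *some profile $m$ for $A$ that is admissible in $H$ satisfies $\mathbb P_{H/C}(x\leftrightarrow A)\le m_x$ for all $x$.*

**Corollary 1.** *Let $\Gamma_H(A)$ be the maximum of $\sum_x m_x$ over the profiles for $A$ that are admissible in $H$. Then*
$$\tfrac12\,\Gamma_{H/C}(A)\ \le\ \sigma_H(A)\ \le\ \Gamma_{CH}(A).$$

The second result concerns transmission between two sets. It is stated for the effective hazard, so it captures both very small connection probabilities and exponentially small disconnection probabilities.

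**Proposition 2.** *For disjoint nonempty $A,B\subset V$, let*
$$\mathrm{Cap}_H(A,B)=\max_m\ \min_{B\subset S\subset V\setminus A}c(S),$$
*where $m$ ranges over the profiles for $A\cup B$ that are admissible in $H$. Then*
$$\mathrm{Cap}_{H/C}(A,B)\ \le\ h_H(A,B)\ \le\ \mathrm{Cap}_{CH}(A,B).$$

For the upper bounds, we increase the hazards around each vertex at a rate equal to its current infection probability. The long-time behavior of this flow produces an admissible profile.

For the lower bounds, we group the vertices by the order of magnitude of $m_x$ and assign each group in turn to the side of $A$ or of $B$. Condition (1) pays for the vertices whose side is uncertain, and a gluing inequality pays for the others. The number of groups is unbounded, so the main difficulty is to pass from one group to the next without losing a constant factor.

## 4 Application to epidemiology and percolation

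### 4.1 The SIR model

Consider a Susceptible-Infected-Removed epidemic with a symmetric matrix $\beta$ of contact rates and a deterministic infectious period $t$. Its final state is that of the cascade with $H=t\beta$. Given any sequence of networks and initial sets, Corollary 1 shows that the expected final size is $\Omega(n)$ for some fixed $t$ if and only if $\Gamma_{t\beta}(A)=\Omega(n)$ for some fixed $t$. The two thresholds in $t$ differ by at most a factor $C$.

### 4.2 Bond percolation

Let $K_{\max}$ be a largest open cluster. The following result complements the spectral upper bound of [16] with an estimate in both directions.

**Corollary 2.** *Let $\gamma(H)=\frac1n\max_{a\in V}\Gamma_H(\{a\})$. Then*
$$\tfrac12\,\gamma(H/C)\ \le\ \frac{\mathbb E_H|K_{\max}|}{n}\ \le\ \sqrt{\gamma(CH)} .$$

Now let $G=(V,E)$ be an infinite, connected, locally finite graph. Let $\rho_*(G)\in[0,\infty]$ be the supremum of the numbers $\rho\ge0$ for which there is a function $m:V\to[0,1]$, not identically zero, such that every tree of cuts with finite sets satisfies
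$$\max_S\sum_{\substack{x\in S,\ y\notin S\\ \{x,y\}\in E}}m_xm_y\ \ge\ \rho\,N\min_x m_x^2 .\tag{3}$$

**Proposition 3.** *For every such graph,*
$$\frac1{C\rho_*(G)}\ \le\ -\ln\bigl(1-p_c(G)\bigr)\ \le\ \frac{C}{\rho_*(G)} .$$
*In particular, $p_c(G)<1$ if and only if $\rho_*(G)>0$, and $p_c(G)=0$ if and only if $\rho_*(G)=\infty$.*

## 5 Application to particular networks

The following examples show what each ingredient of (1) measures and how the condition can be checked.

### 5.1 Two hubs

Let two hubs $u,v$ have $\ell$ common neighbors, each joined to $u$ with hazard $a$ and to $v$ with hazard $b$, where $a+b\le1$. By (2), an admissible profile for $\{u,v\}$ is at most $a+b$ on these neighbors. The value $a+b$ is admissible, because then $c(S)=|S|(a+b)^2$, and the leftmost leaf of a tree has $|S|\ge N$. Therefore
$$\mathrm{Cap}_H(u,v)=\ell(a+b)\min(a,b)\in[\ell ab,\,2\ell ab].$$
For $a=\ell^{-1/4}$ and $b=1/\ell$ this tends to $0$, although the spectral radius tends to infinity. Profiles that take small values are needed here.

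### 5.2 Paths

Take a path with $\ell$ interior vertices and hazard $w$ on each edge, and let $A$ consist of its two ends. Binary search among the initial segments of the interior gives a tree of depth $\lfloor\log_2(\ell+1)\rfloor$ with capacities at most $2w$. Hence $m\equiv1$ is not admissible when $2w<\lfloor\log_2(\ell+1)\rfloor$.

Conversely, at most $(\ell+2)^k$ sets disjoint from $A$ have at most $k$ boundary edges, and a tree has $2^N$ distinct sets. So $m\equiv1$ is admissible when $w\ge\log_2(\ell+2)$. Deep trees thus detect the threshold $w\asymp\ln\ell$, which neither the spectral radius nor the minimum cut detects.

### 5.3 Expanders and Erdős–Rényi networks

Suppose that the total hazard leaving each set $S$ is at least $2\min(|S|,n-|S|)$. Going alternately left and right in a tree leads to a set $S$ with $|S|\ge N/2$ and $n-|S|\ge N/2$. So $m\equiv1$ is admissible for every nonempty $A$, whatever the degrees. For the complete graph with hazards $\lambda/n$, this gives $\gamma=1$ when $\lambda\ge4$. When $\lambda<1$, (2) gives $\gamma\le1/(n(1-\lambda))$.

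### 5.4 Uniformly transient graphs

Suppose that every vertex of $G$ has effective resistance at most $r$ to infinity, and take $m\equiv1$. We use the energy argument of online learning on graphs [13]. Going down a tree of cuts, record the infimum of the Dirichlet energy over finitely supported functions that agree with the answers so far, coded as $1$ and $0$. At each node, choose the answer farther from the current minimizer. By orthogonality, the energy increases by at least $1/(4r)$. At the leaf $S$ it is at most $c(S)$. Hence $\rho_*(G)\ge1/(4r)$, and we recover the theorem of [8] that such graphs have $p_c<1$.

## 6 Conclusion

The linear constraints behind the spectral bound extend to a family of cut constraints that determines influence and percolation on every undirected network, up to a universal rescaling of the hazards. The constant given by our proof is very large. The formulas are structural, and we do not claim that they can be evaluated in polynomial time. Directed networks and site percolation are not covered, since the proof uses undirected independent edges in an essential way, notably in Lemma 2.

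## References

[1] M. Aizenman and D. Barsky. Sharpness of the phase transition in percolation models. *Comm. Math. Phys.* 108, 1987.

[2] I. Benjamini and O. Schramm. Percolation beyond $\mathbb Z^d$, many questions and a few answers. *Electron. Comm. Probab.* 1, 1996.

[3] J. van den Berg, O. Häggström and J. Kahn. Some conditional correlation inequalities for percolation and related processes. *Random Structures Algorithms* 29, 2006.

[4] B. Bollobás, C. Borgs, J. Chayes and O. Riordan. Percolation on dense graph sequences. *Ann. Probab.* 38, 2010.

[5] M. Christoph, P. Morawski and Y. Wigderson. The critical probability for percolation on finite graphs. arXiv:2608.19145.

[6] M. Draief, A. Ganesh and L. Massoulié. Thresholds for virus spread on networks. *Ann. Appl. Probab.* 18, 2008.

[7] H. Duminil-Copin, S. Goswami, A. Raoufi, F. Severo and A. Yadin. Existence of phase transition for percolation using the Gaussian free field. *Duke Math. J.* 169, 2020.

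[8] P. Easo, F. Severo and V. Tassion. Counting minimal cutsets and $p_c<1$. *Forum Math. Pi*, 2025.

[9] N. Gladkov and A. Zimin. Bond percolation does not simulate site percolation. arXiv:2404.08873. See also N. Gladkov, Percolation inequalities and decision trees, arXiv:2408.08457.

[10] J.-B. Gouéré. On the proof of the Kozma–Nitzan conjecture. arXiv:2610.30063.

[11] G. Grimmett. *Percolation*, second edition. Springer, 1999.

[12] I. Hartarsky, F. Severo and A. Teixeira. Weighted isoperimetry implies percolation. arXiv:2609.07768.

[13] M. Herbster, M. Pontil and L. Wainer. Online learning over graphs. *ICML*, 2005.

[14] D. Kempe, J. Kleinberg and É. Tardos. Maximizing the spread of influence through a social network. *KDD*, 2003.

[15] G. Kozma and S. Nitzan. A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. arXiv:2401.12397.

[16] R. Lemonnier, K. Scaman and N. Vayatis. Tight bounds for influence in diffusion networks and application to bond percolation and epidemiology. arXiv:1407.4744.

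[17] N. Littlestone. Learning quickly when irrelevant attributes abound. *Machine Learning* 2, 1988.

[18] L. Lovász. Submodular functions and convexity. In *Mathematical Programming: The State of the Art*, 1983.

[19] R. Lyons. Random walks and percolation on trees. *Ann. Probab.* 18, 1990.

[20] OpenAI. Critical bond and site percolation on the cubic lattice. Preprint, github.com/openai/math, 2026.

## APPENDIX

### Mathematical arguments

Networks may have parallel edges, whose hazards add. We use the following notation.

- $\mathrm{cl}(A)$ is the set of vertices connected to $A$.
- $H(A,B)=\sum_{x\in A,\,y\in B}H_{xy}$.
- $h_{\setminus W}$ is the effective hazard in the network with the vertices of $W$ deleted.
- $Q_{A,B}=\mathbb P(\,\cdot\mid A\nleftrightarrow B)$. The sets $A$ and $B$ may be empty.

For $x\notin A\cup B$,
$$h(A\cup\{x\},B)-h(A,B)=-\ln\bigl(1-Q_{A,B}(x\leftrightarrow B)\bigr).\tag{4}$$

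Besides the Harris and BK inequalities [11], we use three known facts.

**The van den Berg–Häggström–Kahn (BHK) inequalities** [3]. Let $\mathcal C_A$ be the set of open edges meeting $\mathrm{cl}(A)$. Under $Q_{A,B}$, two increasing functions of $\mathcal C_A$ have nonnegative covariance. An increasing function of $\mathcal C_A$ and an increasing function of $\mathcal C_B$ have nonpositive covariance. The case of sets follows from that of single vertices by identifying vertices.

**The Lovász extension** [18]. If the set function $F$ is nondecreasing and submodular, with $F(\emptyset)=0$, then $f\mapsto\int_0^1F(\{f>t\})\,dt$ is nondecreasing and convex on vectors $f$ with entries in $[0,1]$. By Jensen's inequality, if a random subset $B'$ of $B$ contains each element with probability at least $\alpha$, then
$$\mathbb E F(B')\ge\alpha F(B).\tag{5}$$

**The Gibbs inequality.** For probability measures $P,Q$ and a function $f$ with values in $[0,\infty]$,
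$$-\ln \mathbb E_P\,e^{-f}\le \mathbb E_Q f+\mathrm{KL}(Q\,|\,P).\tag{6}$$

We first collect some properties of the effective hazard. The first is due to van den Berg and Kahn (see [3]).

**Lemma 1.** *Let $A$ and $B$ be disjoint.*

(a) *The function $h(A,\cdot)$ is nondecreasing and submodular on subsets of $V\setminus A$.*

(b) *If $A\subset A'$, $B\subset B'$ and $A'\cap B'=\emptyset$, then $h(A',B)+h(A,B')\le h(A',B')+h(A,B)$.*

(c) *Multiplying the hazards of the edges incident to $B$ by $R\ge1$ multiplies $h(A,B)$ by at most $R$.*

(d) *If $B\subset S\subset V\setminus A$, then*
$$h(A,B)\le2\sum_{y\in S,\ z\notin S}H_{yz}\,\mathbb P(y\leftrightarrow A\cup B)\,\mathbb P(z\leftrightarrow A\cup B).$$

*Proof.* (a) By BHK, the events $A\nleftrightarrow B$ and $A\nleftrightarrow B'$ are positively correlated under $Q_{A,B\cap B'}$.

(b) By BHK, the events $A'\nleftrightarrow B$ and $A\nleftrightarrow B'$ are negatively correlated under $Q_{A,B}$. Their intersection contains $\{A'\nleftrightarrow B'\}$.

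(c) Let $K$ be the set of vertices connected to $A$ when $B$ is deleted. Then $h(A,B)=-\ln\mathbb E e^{-H(K,B)}$, and we apply Jensen's inequality.

(d) Multiply the hazards of the edges leaving $S$ by $t\in[0,1]$. At $t=0$ we have $h(A,B)=0$. At every $t$,
$$\frac{\partial h(A,B)}{\partial H_{yz}}=Q_{A,B}(y\leftrightarrow A,\ z\leftrightarrow B)+Q_{A,B}(y\leftrightarrow B,\ z\leftrightarrow A).$$
Conditioning on $\mathrm{cl}(A)$ bounds the first term by $Q_{A,B}(y\leftrightarrow A)\,\mathbb P(z\leftrightarrow B)$. By Harris' inequality, this is at most $\mathbb P(y\leftrightarrow A)\,\mathbb P(z\leftrightarrow B)$, which increases with $t$. The second term is symmetric. We conclude by integrating over $t$. ∎

The next lemma says that forbidding a connection between $A$ and $B$ cannot detach a third vertex from both. It is a conditional relative of the results of Gladkov and Zimin [9] on simulating a hyperedge.

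**Lemma 2.** *For disjoint $A,B$ and any vertex $x$, we have $\mathbb P(x\leftrightarrow A\cup B)\le4\,Q_{A,B}(x\leftrightarrow A\cup B)$.*

*Proof.* Let $\pi=\mathbb P(x\nleftrightarrow A\cup B)$, $M=Q_{A,B}(x\leftrightarrow A\cup B)$ and $g(M)=(1-2M)_+^2$. Since $g(M)\ge1-4M$, it is enough to prove $\pi\ge g(M)$. We use induction on the number of edges. The claim is clear if $x\in A\cup B$ or if $x$ has no edge.

Otherwise, choose an edge $e=\{x,z\}$ and let its hazard be a variable $t\ge0$. The index $\infty$ refers to the network with $e$ contracted. By induction, the claim holds at $t=0$ and at $t=\infty$. The probability $f(t)$ of any event satisfies $f'=f_\infty-f$. At parameter $t$, write $Q=Q_{A,B}$ and
$$w=Q(x\leftrightarrow A,\ z\leftrightarrow B)+Q(x\leftrightarrow B,\ z\leftrightarrow A),\qquad y=Q(z\leftrightarrow A\cup B\mid x\nleftrightarrow A\cup B).$$
Under $Q_{A\cup\{x\},B}$, the events $x\leftrightarrow A$ and $z\leftrightarrow B$ are negatively correlated. Hence
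$$Q(z\leftrightarrow B\mid x\leftrightarrow A)\le Q(z\leftrightarrow B\mid x\nleftrightarrow A\cup B)\le y.$$
Together with the symmetric bound, this gives $w\le My$.

Contracting $e$ multiplies $\mathbb P(A\nleftrightarrow B)$ by $1-w$, and multiplies $\mathbb P(A\nleftrightarrow B,\ x\nleftrightarrow A\cup B)$ by $1-y$. Therefore
$$\Delta:=M_\infty-M=\frac{(1-M)(y-w)}{1-w}\ge(1-M)^2y,\qquad M'=(1-w)\Delta .$$
Since $\pi_\infty\ge g(M+\Delta)$, we obtain
$$\bigl(\pi-g(M)\bigr)'\ge-\bigl(\pi-g(M)\bigr)+J,\qquad J=g(M+\Delta)-g(M)-g'(M)(1-w)\Delta .$$
It remains to check that $J\ge0$. This is clear when $M\ge1/2$. Otherwise put $u=1-2M$, so that
$$J=(u-2\Delta)_+^2-u^2+4u\Delta(1-w).$$
If $2\Delta\le u$, then $J=4\Delta(\Delta-uw)$, and $uw\le(1-M)^2y\le\Delta$. If $2\Delta>u$, then $J\ge u^2(1-2w)$, and $w\le M<1/2$. In both cases $J\ge0$. ∎

We now prove a gluing inequality. Kozma and Nitzan [15] conjectured that a vertex likely to reach a set, each point of which is likely to reach a target, is itself likely to reach the target. This was proved in 2026 (see [10, 20]). We need a version for effective hazards, and prove it by a different argument.

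**Lemma 3.** *Let $W\subset T\subset V$ and $K\subset V\setminus T$. Let $Q$ be a probability measure of the form $Q(\omega)=\varphi(\mathrm{cl}(T))\,\mathbb P(\omega)$, where $\varphi\ge0$ vanishes on sets meeting $K$. Let $D$ be the relative entropy of $Q$ with respect to $\mathbb P$, both restricted to the edges not incident to $W$. For $x\notin W$, put $v(x)=Q(x\leftrightarrow T)$. Then*
$$\int_0^1h_{\setminus W}\bigl(K,\{v>\theta\}\bigr)\,3\theta^2\,d\theta\le432\,D .$$
*In particular, if $v\ge\theta>0$ on a set $U\subset V\setminus W$, then $h_{\setminus W}(K,U)\le432\,\theta^{-3}D$.*

*Proof.* Splitting edges into parallel edges changes neither side, so we may assume that all edge probabilities are at most $1/2$. We use induction on the number of edges. Write $F=h_{\setminus W}(K,\cdot)$, and denote the integral by $\Phi(F,v)$. It is the Lovász extension of $F$ evaluated at $v^3$, so it is convex in $v$ by Lemma 1(a).

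If no edge joins $K$ to $V\setminus(K\cup W)$, then $F=0$. Otherwise choose such an edge $e$, with probability $p$ and endpoint $z\notin K\cup W$.

*Conditioning on $e$.* Let $Q_0$ and $Q_1$ be the laws of the other edges under $Q$, given that $e$ is closed and open respectively. Then $Q_0$ has the required form for $K$, and $Q_1=Q_0(\,\cdot\mid z\nleftrightarrow T)$ has the required form for $K\cup\{z\}$. Let $F_i,v_i,D_i$ be the corresponding objects in the network without $e$, and set $F_1(B)=\infty$ if $z\in B$.

Put $w=v_0(z)$ and $q=Q(e\text{ is open})$, and let $d$ denote binary relative entropy. Then
$$q=\frac{p(1-w)}{1-pw},\qquad v=(1-q)v_0+qv_1,\qquad v_1\ge v_0-w,$$
$$D=d(q|p)+(1-q)D_0+qD_1,\qquad e^{-F}=(1-p)e^{-F_0}+pe^{-F_1}.$$
If $w=1$, then $q=0$ and the terms involving $Q_1$ are omitted.

*Comparing the integrals.* By Lemma 1(b), the set function
$$F_1-F=\ln\bigl(p+(1-p)e^{F_1-F_0}\bigr)$$
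is nonnegative and nondecreasing. Let $B_\theta=\{v_0>\theta\}$. Since $\{v_1>\theta\}\supset B_{\theta+w}$,
$$\Phi(F,v_1)\le\Phi(F_1,v_1)-\int_w^1(F_1-F)(B_\theta)\,3(\theta-w)^2\,d\theta .$$
By convexity, it follows that
$$\Phi(F,v)\le(1-q)\Phi(F_0,v_0)+q\,\Phi(F_1,v_1)+\int_0^1\bigl[b\,(F-F_0)-a\,(F_1-F)\bigr](B_\theta)\,d\theta,\tag{7}$$
where $a=3q(\theta-w)_+^2$ and $b=3(1-q)\theta^2$. Note that $a=0$ whenever $z\in B_\theta$, and we use the convention $0\cdot\infty=0$.

Put $r=a/(a+b)$. By (6), $F\le(1-r)F_0+rF_1+d(r|p)$. So the integrand in (7) is at most $(a+b)\,d(r|p)\le3\theta^2d(r|p)$.

*Comparing the entropies.* Define $u\in[0,1]$ by $1-u=(1-w)(1-w/\theta)_+^2$. Then $u\le3w/\theta$ and $r=p(1-u)/(1-pu)$, so $0\le p-r\le pu$. Hence
$$d(r|p)\le\frac{(p-r)^2}{p(1-p)}\le\frac{18pw^2}{\theta^2},$$
and the integral in (7) is at most $54pw^2$. On the other hand $p-q\ge pw/2$, so
$$d(q|p)\ge\frac{(p-q)^2}{2p}\ge\frac{pw^2}8 .$$
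The integral in (7) is therefore at most $432\,d(q|p)$. The induction hypothesis and the formula for $D$ complete the proof. ∎

### Proofs of the upper bounds in Propositions 1 and 2

We start with an inhomogeneous form of the Aizenman–Barsky inequality, proved by their argument [1].

**Lemma 4.** *Let $M_x=\mathbb P_H(x\leftrightarrow A)$. For every vertex $o$,*
$$M_o(1-M_o)\le\sum_{\{y,z\}}(M_y+M_z)\,H_{yz}\,\frac{\partial M_o}{\partial H_{yz}} .$$

*Proof.* Assume $o\notin A$, and split every edge into $k$ equal parallel edges. By the BK inequality, two edge-disjoint open paths join $o$ to $A$ with probability at most $M_o^2$.

If $o\leftrightarrow A$ and there are no two such paths, Menger's theorem gives a last open pivotal edge $e$, traversed from $y$ to $z$. When $e$ is closed, we have $o\leftrightarrow y$ and $o\nleftrightarrow A$. Moreover, either $z\in A$ or two edge-disjoint open paths join $z$ to $A$. Conditioning on $\mathrm{cl}(o)$ and applying BK outside it, we see that this situation has probability at most
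$$p_e\,M_z\,\mathbb P(o\leftrightarrow y,\ o\nleftrightarrow A,\ z\leftrightarrow A\mid e\text{ closed}).$$
The two orientations of $e$ together contribute at most
$$(M_y+M_z)\,p_e\frac{\partial M_o}{\partial p_e}=(M_y+M_z)\bigl(e^{H_{yz}/k}-1\bigr)\frac{\partial M_o}{\partial H_{yz}} .$$
We sum over $e$ and let $k\to\infty$. ∎

**Lemma 5.** *There is a universal $C_1$ such that, for every network and every nonempty $A$, some profile $m$ for $A$ is admissible in $C_1H$ and satisfies $m_x\ge\mathbb P_H(x\leftrightarrow A)$ for all $x$.*

*Proof. Construction of the profile.* Solve the system
$$a_x(0)=1,\qquad a_x'=M_x\,a_x,$$
where $M_x(s)=\mathbb P_{H(s)}(x\leftrightarrow A)$ and $H_{xy}(s)=H_{xy}a_x(s)a_y(s)$. The system is smooth and $1\le a_x(s)\le e^s$, so the solution exists for all $s\ge0$. By Lemma 4,
$$M_x'\ge M_x(1-M_x).$$
Define
$$m_x=\lim_{s\to\infty}e^{-s}a_x(s)=\exp\Bigl(-\int_0^\infty(1-M_x)\Bigr).$$
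This is a profile for $A$, and $a_x(s)\ge e^sm_x$.

When $M_x>0$, we integrate $(\ln M_x)'\ge1-M_x$ over $[s,\infty)$. We also integrate $(1-M_x)'\le-M_x(1-M_x)$ over $[0,s]$. This gives
$$a_x(s)M_x(s)\le e^sm_x,\qquad1-M_x(s)\le1/a_x(s).\tag{8}$$
At $s=0$, the first inequality reads $\mathbb P_H(x\leftrightarrow A)\le m_x$.

*Admissibility.* Fix a tree of cuts of depth $N$ whose sets avoid $A$. Let $\mu$ be the minimum of $m$ over its vertices, which we may assume positive. We work in $H(s)$ with $e^s=2/\mu$. By (8), $M_x\ge1/2$ on the set $U=\{m\ge\mu\}$, which contains $A$. We claim that
$$\mathbb P(y\leftrightarrow U)\le C_0M_y\quad\text{for all }y,\qquad C_0=432\cdot4^3\cdot\tfrac43 .\tag{9}$$
This is clear if $M_y\ge1/4$. Otherwise $Q_{\{y\},A}(x\leftrightarrow A)\ge M_x-M_y\ge1/4$ for all $x\in U$. We apply Lemma 3 to this measure, with $K=\{y\}$, $T=A$ and $W=\emptyset$. Here $D=-\ln(1-M_y)\le\frac43M_y$, and (9) follows because $\mathbb P(y\leftrightarrow U)\le h(\{y\},U)$.

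We now go down the tree, starting with $T^+=A$ and $T^-=\emptyset$. Let $x$ be written at the current node. By Lemma 2, under $Q_{T^+,T^-}$ one of the events $x\leftrightarrow T^+$ and $x\leftrightarrow T^-$ has probability at least $1/16$. In the first case, add $x$ to $T^-$ and go left. Otherwise, add $x$ to $T^+$ and go right. By (4), $h(T^+,T^-)$ increases by at least $1/16$.

We arrive at a leaf $S$ with $T^-\subset S\subset V\setminus T^+$ and $T^+\cup T^-\subset U$. Lemma 1(d), (9) and (8) give
$$\frac N{16}\le2C_0^2\sum_{y\in S,\ z\notin S}H_{yz}\,a_yM_y\,a_zM_z\le\frac{8C_0^2}{\mu^2}\,c(S),$$
where $c$ is computed in $H$. So we can take $C_1=128\,C_0^2$. ∎

Part 2 of Proposition 1 is Lemma 5 applied to $H/C$, for any $C\ge C_1$. For Proposition 2, apply Lemma 5 to $A\cup B$. Lemma 1(d) then gives $h_H(A,B)\le2\min_Sc(S)\le\mathrm{Cap}_{C_1H}(A,B)$.

### Proofs of the lower bounds in Propositions 1 and 2

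Lemma 3 enlarges one of two sets that are conditioned to be disconnected. We need to enlarge both. We cannot simply apply the lemma twice, because enlarging one set changes the conditioning and may destroy the hypothesis on the other.

Fix $\eta\in(0,1/12]$ whose binary entropy satisfies $\mathrm{Ent}(\eta)\le1/(64\cdot3456)$.

**Lemma 6.** *There is a universal $C_2$ with the following property. Let $T^+,T^-$ be disjoint, $Q=Q_{T^+,T^-}$ and $W\subset T^+$. Let $D$ be the relative entropy of $Q$ with respect to $\mathbb P$ on the edges not incident to $W$. Suppose that $U^+,U^-\subset V\setminus W$ satisfy $Q(x\leftrightarrow T^\pm)\ge1-\eta$ for all $x\in U^\pm$. Then*
$$h_{\setminus W}(U^+,U^-)\le C_2D .$$

*Proof.* The sets $U^+$ and $U^-$ are disjoint, and we may assume $T^-\subset U^-$. Primes refer to the network with $W$ deleted.

*Reduction to a small set.* Start with $B=T^-$. As long as some $x\in U^-\setminus B$ has $Q'_{U^+,B}(x\leftrightarrow U^+)\ge1/16$, add it to $B$. Let $k$ be the number of vertices added, and let $g=h'(U^+,B)$ for the final set $B$. By (4), $g\ge k/16$.

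Under $Q$, open paths to $T^-$ avoid $W$. Harris' inequality therefore gives $\mathbb P'(x\leftrightarrow T^-)\ge1-\eta\ge1/2$ for $x\in U^-$. By Lemma 2 and the stopping rule,
$$Q'_{U^+,B}(x\leftrightarrow B)\ge\tfrac18-\tfrac1{16}=\tfrac1{16}\qquad(x\in U^-).$$
The relative entropy of $Q'_{U^+,B}$ with respect to $\mathbb P'$ is $g$. We apply Lemma 3 in the primed network, with $K=U^+$, $T=B$ and no further deletion. This yields
$$h'(U^+,U^-)\le432\cdot16^3\,g .\tag{10}$$

*Bound on $g$.* Under $Q$, consider the random set $\xi=B\cap\mathrm{cl}(T^-)$. It contains each element of $B$ with probability at least $1-\eta$, and its entropy is at most $k\,\mathrm{Ent}(\eta)$. For each value $b$ with $\pi_b=Q(\xi=b)>0$, define
$$Q_b(\omega)=Q(\omega)\,\frac{Q\bigl(\xi=b\mid\mathrm{cl}(T^+)\bigr)}{\pi_b}.$$
This measure has the form required in Lemma 3, with $T=T^+$ and $K=b$. It satisfies $Q_b(x\leftrightarrow T^+)=Q(x\leftrightarrow T^+\mid\xi=b)$.

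Let $U_b$ be the set of $x\in U^+$ for which this probability is at least $1/2$. Let $D_b$ be the relative entropy of $Q_b$ with respect to $\mathbb P$ on the edges not incident to $W$. Lemma 3 gives
$$h'(U_b,b)\le3456\,D_b .$$
Since $Q=\sum_b\pi_bQ_b$ and $Q_b\le Q/\pi_b$,
$$\sum_b\pi_bD_b\le D+\sum_b\pi_b\ln\frac1{\pi_b}\le D+k\,\mathrm{Ent}(\eta).$$
By Markov's inequality, each $x\in U^+$ belongs to $U_\xi$ with probability at least $1-2\eta$. Lemma 1(b) and (5) then give
$$\mathbb E\,h'(U_\xi,\xi)\ge\mathbb E\,h'(U_\xi,B)+\mathbb E\,h'(U^+,\xi)-g\ge(1-3\eta)\,g .$$
Combining these bounds, $\frac34g\le3456D+k/64\le3456D+g/4$. Hence $g\le6912D$, and (10) completes the proof. ∎

Fix an integer $R\ge4C_2+1$. The next lemma passes from one scale to the next.

Suppose that $V$ is partitioned into $Y$, $X$ and $L$, and that $Y$ is partitioned into $Y^+$ and $Y^-$. Let $\widetilde H$ be obtained from $H$ by multiplying the hazard of each edge by $R$ for each of its endpoints in $Y$. A *link* is an open path with both ends in $X\cup Y$ and all interior vertices in $L$. A sign vector $\tau\in\{+,-\}^X$ partitions $X$ into $X^+$ and $X^-$. Define
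$$\Lambda_0=-\ln\mathbb P_{\widetilde H}(\text{no link joins }Y^+\text{ to }Y^-),$$
$$\Lambda(\tau)=-\ln\mathbb P_{\widetilde H}(\text{no link with an end in }X\text{ joins opposite signs}).$$
Any open path between opposite signs contains a link between opposite signs. By Harris' inequality,
$$h_{\widetilde H}(Y^+\cup X^+,\,Y^-\cup X^-)\le\Lambda_0+\Lambda(\tau).\tag{11}$$

**Lemma 7.** *Let $Y^\pm\subset T^\pm\subset Y^\pm\cup X^\pm$. Suppose that, in the network $H$, we have $Q_{T^+,T^-}(x\leftrightarrow T^\pm)\ge1-\eta$ for all $x\in X^\pm$. Then*
$$\Lambda_0+2\Lambda(\tau)\le R^2\,h_H(T^+,T^-).$$

*Proof.* Write $F=h_H(T^+,T^-)$ and $Q=Q_{T^+,T^-}$. Let $D^\pm$ be the relative entropy of $Q$ with respect to $\mathbb P_H$ on the edges not incident to $Y^\pm$. Harris' inequality, Lemma 1(c) and Lemma 6 give
$$\Lambda(\tau)\le R\,h_{\setminus Y^+}(X^+,X^-\cup Y^-)+R\,h_{\setminus Y^-}(X^-,X^+\cup Y^+)\le RC_2(D^++D^-),\tag{12}$$
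where the effective hazards are computed in $H$.

Let $K$ be the set of vertices connected to $T^-$ when $Y^+$ is deleted. On the edges not incident to $Y^+$, the density of $Q$ is
$$e^{F}\,\mathbf 1_{\{K\cap T^+=\emptyset\}}\,e^{-H(K,Y^+)} .$$
Hence $\mathbb E_QH(K,Y^+)=F-D^+$. If we multiply the hazards at $Y^+$ by $R$, the effective hazard between $T^+$ and $T^-$ becomes
$$-\ln\mathbb E\bigl[\mathbf 1_{\{K\cap T^+=\emptyset\}}\,e^{-RH(K,Y^+)}\bigr]\le R(F-D^+)+D^+,$$
by (6). Multiplying the hazards at $Y^-$ by $R$ then costs at most a factor $R$, by Lemma 1(c). Therefore
$$\Lambda_0\le h_{\widetilde H}(T^+,T^-)\le R^2F-R(R-1)D^+ .$$
The same bound holds with $D^-$. Averaging the two gives $\Lambda_0\le R^2F-2RC_2(D^++D^-)$, and we conclude with (12). ∎

Admissibility enters through a guessing game. A set $S\subset V\setminus A$ is hidden, and vertices are presented one at a time. For each vertex we guess whether it belongs to $S$, and are then told the answer. The rule below is Littlestone's [17], with a doubling of the budget.

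**Lemma 8.** *Let $m$ be an admissible profile for $A$, and let $\mu>0$. There is a deterministic rule that makes at most $4c(S)/\mu^2$ wrong guesses, for every $S\subset V\setminus A$ and every sequence of vertices in $\{m\ge\mu\}$.*

*Proof.* Define the dimension of a family of sets as the largest depth of a tree of cuts with sets in the family and vertices in $\{m\ge\mu\}$. It is $0$ for a nonempty family with no such tree, and $-1$ for the empty family. For $j\ge0$, the family
$$\mathcal S_j=\{S\subset V\setminus A:\ c(S)<2^j\mu^2\}$$
has dimension at most $2^j-1$, by (1).

Take the least $j$ for which some member of $\mathcal S_j$ agrees with the answers so far. Split these members according to whether they contain the presented vertex, and guess the part of larger dimension. The two parts cannot both have the dimension of their union, so each wrong guess lowers the dimension. Thus at most $2^j$ wrong guesses are made with index $j$.

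If $S\in\mathcal S_0$, no guess is wrong. Otherwise $S\in\mathcal S_J\setminus\mathcal S_{J-1}$ for some $J\ge1$, and the number of wrong guesses is less than $2^{J+1}\le4c(S)/\mu^2$. ∎

For disjoint $A,B$, write $\kappa(A,B)=\min\{c(S):B\subset S\subset V\setminus A\}$. Put $C_3=8R^4\ln(1/\eta)$.

**Lemma 9.** *If $m$ is a profile for $A\cup B$ that is admissible in $H$, then $h_{C_3H}(A,B)\ge C_3R^{-2}\,\kappa(A,B)$.*

*Proof.* Deleting the vertices with $m_x=0$ changes no capacity and can only lower the effective hazard. So we assume $m>0$. For $k\ge0$, let
$$V_k=A\cup B\cup\{m>R^{-k}\},$$
and let $j(x)$ be the least $k$ with $x\in V_k$. Then $m_x\le R^{1-j(x)}$. Define the networks
$$H^k_{xy}=C_3H_{xy}\,R^{(k-j(x))_++(k-j(y))_+}.$$
Capacities always refer to the original $H$ and $m$. We prove by downward induction on $k$ that every partition of $V_k$ into $Y^+$ and $Y^-$ satisfies
$$h_{H^k}(Y^+,Y^-)\ge C_3R^{2k-2}\,\kappa(Y^+,Y^-).\tag{13}$$
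The case $k=0$ gives the lemma. When $V_k=V$, the left side is $H^k(Y^+,Y^-)$, and (13) follows from $R^{k-j(x)}\ge R^{k-1}m_x$.

Assume (13) for $k+1$, and fix a partition of $Y=V_k$. We use the notation of Lemma 7 for the network $H^k$, with $X=V_{k+1}\setminus V_k$. Then $\widetilde H=H^{k+1}$. Let $\tau^0$ be a sign vector that minimizes $\Lambda$.

*Assigning signs.* Start with $T^\pm=Y^\pm$, and run the rule of Lemma 8 with $\mu=R^{-k-1}$. For each $x\in X$ outside $T^+\cup T^-$, consider the guess that the rule would make next. The *predicted sign* of $x$ is $-\tau^0_x$ if this guess is "$x\in S$", and $\tau^0_x$ otherwise.

Suppose that some such $x$, with predicted sign $\epsilon$, satisfies $Q_{T^+,T^-}(x\leftrightarrow T^\epsilon)<1-\eta$ in $H^k$. Then add $x$ to $T^{-\epsilon}$, present $x$ to the rule, and declare its guess wrong. By (4), $h_{H^k}(T^+,T^-)$ increases by at most $\ln(1/\eta)$.

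Repeat this until no such vertex remains, and let $N$ be the number of steps. Let $\tau$ give each added vertex the sign of its set $T^\pm$, and each other vertex of $X$ its final predicted sign. Lemma 7 applies, so
$$\Lambda_0+2\Lambda(\tau)\le R^2\,h_{H^k}(Y^+,Y^-)+R^2N\ln(1/\eta).\tag{14}$$

*Counting the steps.* Let $Z=\{x\in X:\tau_x\ne\tau^0_x\}$. Every set $S$ with $S\cap V_{k+1}=Z$ avoids $A\cup B$ and agrees with all the answers given to the rule. Lemma 8 and the induction hypothesis yield
$$N\le4R^{2k+2}\,\kappa(V_{k+1}\setminus Z,\,Z)\le\frac{4R^2}{C_3}\,h_{H^{k+1}}(V_{k+1}\setminus Z,\,Z).$$
An open path from $Z$ to $V_{k+1}\setminus Z$ contains a link between these two sets. This link has an end in $X$, and its ends have opposite signs under exactly one of $\tau$ and $\tau^0$. By Harris' inequality and the choice of $\tau^0$,
$$h_{H^{k+1}}(V_{k+1}\setminus Z,\,Z)\le\Lambda(\tau)+\Lambda(\tau^0)\le2\Lambda(\tau).$$
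By the choice of $C_3$, we obtain $R^2N\ln(1/\eta)\le\Lambda(\tau)$.

*Closing the induction.* We insert this bound in (14), then use (11) and the induction hypothesis:
$$R^2\,h_{H^k}(Y^+,Y^-)\ge\Lambda_0+\Lambda(\tau)\ge C_3R^{2k}\,\kappa(Y^+\cup X^+,\,Y^-\cup X^-)\ge C_3R^{2k}\,\kappa(Y^+,Y^-).$$
This is (13). ∎

We set $C=\max(C_1,R^2C_3)$. Since $C_3\ge R^2$, Lemma 9 gives $h_{CH}(A,B)\ge\mathrm{Cap}_H(A,B)$. This completes the proof of Proposition 2.

*Proof of part 1 of Proposition 1.* Let $x\notin A$ with $m_x>0$. Add a new vertex $b$, joined only to $x$, with hazard $\varepsilon\le m_x$, and put $m_b=1$. The capacities of subsets of $V\setminus A$ do not decrease, so the extended profile is admissible for $A\cup\{b\}$.

Let $S$ contain $b$ and avoid $A$. If $x\notin S$, its capacity is at least $\varepsilon m_x$. If $x\in S$, we apply (1) in the original network to the tree with leaves $S\setminus\{b\}$ and $\emptyset$. This shows that the capacity is at least $m_x^2\ge\varepsilon m_x$. By Lemma 9,
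$$-\ln\Bigl(1-(1-e^{-C_3\varepsilon})\,\mathbb P_{C_3H}(x\leftrightarrow A)\Bigr)\ge C_3R^{-2}\varepsilon\,m_x .$$
Letting $\varepsilon\to0$ gives $\mathbb P_{C_3H}(x\leftrightarrow A)\ge m_x/R^2$. The union of $R^2$ independent configurations has hazard matrix $R^2C_3H$, so
$$\mathbb P_{CH}(x\nleftrightarrow A)\le(1-m_x/R^2)^{R^2}\le e^{-m_x}.\qquad∎$$

### Proofs of Corollary 1, Corollary 2 and Proposition 3

*Proof of Corollary 1.* Sum the bounds of Proposition 1 over $x$, and use $1-e^{-t}\ge t/2$ for $t\in[0,1]$. ∎

*Proof of Corollary 2.* Every vertex $a$ satisfies $\sigma_H(\{a\})\le\mathbb E|K_{\max}|$. As in [16], we also have
$$(\mathbb E|K_{\max}|)^2\le\mathbb E|K_{\max}|^2\le\sum_a\sigma_H(\{a\}).$$
Both bounds now follow from Corollary 1. ∎

*Proof of Proposition 3.* Put $\beta_c=-\ln(1-p_c(G))$. For a finite set $U\subset V$, let $G_U$ consist of the edges with an endpoint in $U$, and let $A_U$ be the set of its vertices outside $U$.

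Suppose that $m$ satisfies (3) for some $\rho>0$, and choose $o$ with $m_o>0$. For $U\ni o$, consider the profile equal to $m$ on $U$ and to $1$ on $A_U$. It is admissible in $G_U$ with hazard $1/\rho$ on each edge. By Proposition 1, at hazard $C/\rho$ we have $\mathbb P(o\leftrightarrow A_U)\ge1-e^{-m_o}$ for every such $U$. Hence $\beta_c\le C/\rho$.

Conversely, let $\beta>\beta_c$ and fix a vertex $o$. At hazard $\beta$, the cluster of $o$ is infinite with some probability $\theta>0$. Let $U_k\ni o$ be finite sets increasing to $V$. By Proposition 1, $G_{U_k}$ has a profile $m^k$ for $A_{U_k}$ that is admissible at hazard $C\beta$ and satisfies $m^k_o\ge\theta$.

A subsequence of $(m^k)$ converges pointwise to a function $m:V\to[0,1]$ with $m_o\ge\theta$. A given tree of cuts with finite sets lies in $U_k$ for large $k$, and its constraint involves finitely many coordinates. So $m$ satisfies (3) with $\rho=1/(C\beta)$. Thus $\rho_*(G)\ge1/(C\beta)$ for every $\beta>\beta_c$, which is the remaining inequality. ∎
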